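\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}} \def\E{{\mathbb E}} \def\M{{\mathbb M}}
\def\Q{{\mathbb Q}} \def\R{{\mathbb R}} \def\Z{{\mathbb Z}}
\def\cE{{\mathcal E}} \def\cH{{\mathcal H}} \def\cR{{\mathcal R}}
\def\one{{\mathbf 1}} \def\ii{{\mathrm i}}
\def\cc{{\curvearrowright}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sh{\operatorname{Sh}}
\newcommand\vol{\operatorname{vol}}

\begin{document}
\title{Hyperbolic shadows and endpoint ergodic theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
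We determine the integrability needed in the pointwise ergodic theorem for ball, shell and bi-sector averages on simple Lie groups of real rank one. These averages converge almost everywhere for every function in $L\log\log L$. In actions with a spectral gap, and so in all actions of $Sp(\ell,1)$, $\ell\ge2$, and of $F_4^{-20}$, they converge for every integrable function. For $SO(\ell,1)$ and $SU(\ell,1)$ the class $L\log\log L$ is optimal. The positive results come from a maximum principle, proved by covering shadows in hyperbolic space.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Potentials and ergodic theorems}

Throughout, $G$ is a connected simple Lie group with finite center and real rank one. Bowen and Nevo \cite{BN} proved that ball, shell and bi-sector averages on $G$ satisfy the pointwise ergodic theorem in $L\log L$. The aim of this paper is to find out how much integrability such a theorem really requires. The answer is $L^1$ when $G$ has Kazhdan's property (T), and $L\log\log L$ when it does not.

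The positive results use a covering argument on the sphere at infinity, the method of rotations of \cite{BN}, the leading term of the spherical functions, and Markov's inequality for polynomials. The negative result uses an infinite cyclic cover of a hyperbolic manifold with cusps.

We first fix the terminology. An {\bf action} $G\cc(X,\mu)$ is a measure-preserving Borel action on a standard probability space. A finite measure $\nu$ on $G$ operates on functions by
$$\nu f(x)=\int_G f(g^{-1}x)\,d\nu(g),$$
and $\E f=\E[f|G]$ is the conditional expectation on the invariant sets. A family $\{\nu_r\}_{r>0}$ of probability measures is {\bf pointwise ergodic} in a class of functions if, in every action, $\nu_rf\to\E f$ almost everywhere as $r\to\infty$ for each $f$ in the class. We put
$$\Phi(t)=t\log\log(e^e+t),$$
and $L\log\log L$ is the class of $f$ with $\int\Phi(|f|)\,d\mu<\infty$. An action has a {\bf spectral gap} if the representation of $G$ on the kernel of $\E$ in $L^2(X,\mu)$ has no almost invariant vectors.

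Here is the main idea. Let $\beta_n$ be the average over the ball of radius $n$, and $\sigma_n$ the average over its outer shell of width one. Suppose that $f\geq0$ and that at each point of a set $F$ some average $\sigma_nf$ exceeds $\lambda$. Split $F$ into sets $F_n$ according to the radius used, and define a potential on $F$ by
$$P(x)=\sum_{n\ge m}\beta_{n-m+5}\one_{F_n}(x),\qquad x\in F_m .$$
We show that once the points with $P>\Lambda$ are discarded, the function $\sum_n\sigma_n\one_{F_n}$ is bounded by $C\Lambda$ on all of $X$. If at most half of $F$ was discarded, integrating against $f$ gives $\lambda\mu(F)\le 2C\Lambda\|f\|_1$. A weak-type inequality is thus reduced to a bound for the median of $P$, and $L^2$ methods can supply such a bound.

With a spectral gap the median of $P$ is bounded. In general it grows at most like the logarithm of the number of radii used in each dyadic range. For a function of height $\lambda e^d$, polynomial approximation shows that about $d^2$ radii in each dyadic range are enough. This accounts for the double logarithm.

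The scheme is modelled on classical potential theory, where a maximum principle turns an energy bound into a lower bound for capacity. The passage from a maximal inequality to a selection problem is in the spirit of C\'ordoba and Fefferman \cite{CF}.

\subsection{Main results}

Let $G=KAK$ be a Cartan decomposition, and let $m_1\ge1$ and $m_2\ge0$ be the multiplicities of the roots $\alpha$ and $2\alpha$. Write $a_t=\exp(tH_1)$, where $\alpha(H_1)=1$. In the coordinates $ka_tk'$, $t\geq 0$, Haar measure $m_G$ is $J(t)\,dk\,dt\,dk'$, where $dk=dm_K$ is Haar probability measure and
$$J(t)=\sinh^{m_1+m_2}(t)\cosh^{m_2}(t).$$

\begin{defn}\label{def:averages}
Let $\omega$ be a bounded measurable probability density on $K\times K$ and let $r,\epsilon>0$. Restrict the measure $\omega(k,k')J(t)\,dk\,dt\,dk'$ to $t\in[0,r]$, respectively to $t\in[r,r+\epsilon]$, and normalize it. Its image under $(k,t,k')\mapsto ka_tk'$ is denoted by $\beta^\omega_r$, respectively $\sigma^\omega_{r,\epsilon}$. We omit $\omega$ when $\omega=1$.
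\end{defn}

The bi-sector averages $\beta_r^{U,V}$ and $\sigma^{U,V}_{r,\epsilon}$ of \cite{BN} are the normalized Haar measures on the sets $\{ua_tv: u\in U, v\in V\}$, with $t$ in the same ranges. They correspond to the normalized indicator function of the set of pairs $(um,m^{-1}v)$, where $u\in U$, $v\in V$ and $m\in K$ centralizes $A$. In the following statements, $\{\nu_r\}_{r>0}$ is either $\{\beta_r^\omega\}_{r>0}$ or $\{\sigma^\omega_{r,\epsilon}\}_{r>0}$, with $\omega$ and $\epsilon$ fixed but arbitrary.

\begin{thm}\label{thm:main}
Let $G$ be a connected simple Lie group with finite center and real rank one.
\begin{enumerate}
\item The family $\{\nu_r\}_{r>0}$ is pointwise ergodic in $L\log\log L$.
\item There is $C=C(G,\omega,\epsilon)$ such that in every action, for all measurable $f$ and all $\lambda>0$,
$$\mu\Big\{\sup_{r\ge1}\nu_r|f|>\lambda\Big\}\le C\int_X\Phi\big(|f|/\lambda\big)\,d\mu .$$
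\end{enumerate}
\end{thm}

\begin{thm}\label{thm:gap}
If $G\cc(X,\mu)$ has a spectral gap, then $\nu_rf\to\E f$ almost everywhere for every $f\in L^1(X,\mu)$, and
$$\mu\Big\{\sup_{r\ge1}\nu_r|f|>\lambda\Big\}\le \frac{C\|f\|_1}{\lambda}\qquad(\lambda>0).$$
If $G$ is locally isomorphic to $Sp(\ell,1)$, $\ell\ge2$, or to $F_4^{-20}$, this holds in every action, with $C$ independent of the action.
\end{thm}

\begin{thm}\label{thm:sharp}
Let $G$ be locally isomorphic to $SO(\ell,1)$ or $SU(\ell,1)$, $\ell\ge2$. There is an ergodic action $G\cc(X,\mu)$ with the following property. For every nondecreasing $\Psi:[0,\infty)\to[0,\infty)$ with $\Psi(t)=o(t\log\log t)$ as $t\to\infty$, there is a nonnegative $f\in L^1(X,\mu)$ with $\int\Psi(f)\,d\mu<\infty$ such that
$$\limsup_{r\to\infty}\nu_rf=\infty$$
on a set of positive measure. When $\omega=1$ this set has full measure.
\end{thm}

The last two theorems cover all groups of real rank one. By Kostant's theorem, those with property (T) are exactly the ones named in Theorem \ref{thm:gap} (see \cite{BHV}).

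\begin{cor}
The family $\{\nu_r\}_{r>0}$ is pointwise ergodic in $L^1$ if and only if $G$ has property (T).
\end{cor}

\begin{rem}
\begin{enumerate}
\item Radial averages were treated in $L^p$, $p>1$, by Nevo and by Nevo and Stein \cite{N94,N97,NS}. The main theorem of \cite{BN} reaches $L\log L$, for bi-sectors with $U$ and $V$ invariant under the center. Theorem \ref{thm:main} enlarges the class of functions. It also drops the condition on the center, for which a spectral argument is outlined in \cite{BN}.

\item Bowen and Burton \cite{BB} showed that ball averages on $PSL_2(\R)$ are not pointwise ergodic in $L^1$, following Tao's counterexample for free groups \cite{Tao}. They asked whether the $L^1$ theorem holds in actions with a spectral gap. Theorem \ref{thm:gap} answers this affirmatively. Their converse question, whether it fails in every ergodic action without a gap, is not addressed here.

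\item Str\"omberg \cite{Str} proved the weak-type $(1,1)$ inequality for balls in the symmetric space itself. Since $G$ is not amenable, the transference principle does not carry it over to actions. To our knowledge, the $L^1$ ergodic theorem for balls was not previously known for any noncompact simple Lie group.

\item Theorem \ref{thm:sharp} uses the idea of time delays, due to Ornstein \cite{Or} and adapted to groups in \cite{Tao}. The use of cusps to produce the delays is taken from \cite{BB}. Those constructions glue systems together inductively. We place all the delays in a single cyclic cover, which gives the optimal rate and works in all dimensions, including the complex case.

\item Another linear parametrization of $A$ only rescales $r$ and $\epsilon$, and affects only the constants.
\end{enumerate}
\end{rem}

{\it Plan of the paper.} In \S\ref{sec:prelim} we reduce the positive results to a maximal inequality for radial shells and record the analytic facts needed later. In \S\ref{sec:max} we prove the maximum principle and deduce Theorem \ref{thm:gap}. Theorem \ref{thm:main} is proved in \S\ref{sec:loglog}, and Theorem \ref{thm:sharp} in \S\ref{sec:sharp}.

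\section{Preliminaries}\label{sec:prelim}

\subsection{Radial averages and the maximal operator}

Let $S=G/K$, with base point $o$ and with the invariant Riemannian metric for which $d(a_to,o)=|t|$. Volume on $S$ is the image of $m_G$, and $B(p,r)$ is the closed ball in $S$. Put
$$|g|=d(go,o),\qquad B_r=\{g:|g|\le r\},\qquad v(r)=m_G(B_r),\qquad h=m_1+2m_2\ge1 .$$
The letters $C$ and $c$ stand for positive constants which may change from line to line. In \S\S\ref{sec:prelim}--\ref{sec:loglog} they depend only on $G$ unless we say otherwise. For a constant $c_J>0$,
\begin{equation}\label{eq:J}
J(t)=c_Je^{ht}\big(1+O(e^{-2t})\big)\quad(t\ge0),\qquad J'(t)/J(t)=h+O(e^{-2t})\quad(t\ge1).
\end{equation}
For an integer $n\ge1$, let $\sigma_n$ be normalized Haar measure on $\Sigma_n=\{g:n-1<|g|\le n\}$. We have $v(r)\asymp e^{hr}$ for $r\ge1$ and $m_G(\Sigma_n)\asymp e^{hn}$. The operators $\beta_r$ and $\sigma_n$ are self-adjoint, because $|g^{-1}|=|g|$. Define
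$$\M f=\sup_{n\ge1}\sigma_n|f| .$$
For $r\ge1$, each measure $\nu_r$ is at most a constant multiple of some $\beta_n$, and $\beta_n$ is a convex combination of $\sigma_1,\dots,\sigma_n$. Hence
\begin{equation}\label{eq:dom}
\sup_{r\ge1}\nu_r|f|\le C(G,\omega,\epsilon)\,\M f .
\end{equation}

\subsection{Consequences of the method of rotations}

The arguments in this subsection are those of \cite{BN}. We include them because we need the dependence of the constants on the exponent, and general densities $\omega$.

\begin{lem}\label{lem:rot}
Put $t(s)=2\sinh(s/2)$. There are a one-parameter subgroup $\{u_t\}$ of $G$ and continuous paths $w_s,w'_s$ in $K$, both convergent as $s\to\infty$, such that $u_{t(s)}=w_sa_sw_s'$ for all $s\ge0$.
\end{lem}

\begin{proof}
A root vector for $\alpha$ gives a homomorphism $\mathfrak{sl}_2(\R)\to\operatorname{Lie}(G)$ which maps $\mathfrak{so}_2$ into $\operatorname{Lie}(K)$ and $\operatorname{diag}(1/2,-1/2)$ to $H_1$ \cite[Prop.~6.52]{Kn}. It integrates to the universal cover of $SL_2(\R)$. Let $k_\vartheta$ be the rotation matrix of angle $\vartheta$, and define $\vartheta\in(0,\pi/4]$ by $\tan\vartheta=e^{-s/2}$. Multiplying out,
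$$\begin{pmatrix}1&t(s)\\0&1\end{pmatrix}=k_\vartheta\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix}k_{\vartheta-\pi/2}.$$
Lift each matrix to the universal cover along its one-parameter subgroup. Both sides are then continuous in $s$ and trivial at $s=0$, so the identity persists. Now map it to $G$.
\end{proof}

\begin{lem}\label{lem:exp}
Let $E_1,\dots,E_N\subset X$ be disjoint Borel sets with union $E$, let $r_1,\dots,r_N\ge1$, and put $W=\sum_i\beta_{r_i}\one_{E_i}$. Then
$$\|W\|_2\le C\mu(E)^{1/2}\qquad\text{and}\qquad\mu\{W>Cq\}\le e^{-q}\mu(E)\quad\text{for all }q\ge2 .$$
\end{lem}

\begin{proof}
For $r\ge1$ and $0\le s\le r$ we have $J(s)/v(r)\le Ce^{(s-r)/2}\le Ct'(s)/t(r)$. So Lemma \ref{lem:rot} gives
$$\beta_r\le C\,m_K*\Big(\frac1{t(r)}\int_0^{t(r)}\delta_{u_t}\,dt\Big)*m_K .$$
The ergodic maximal operator of a flow has norm at most $p/(p-1)$ on $L^p$. Therefore $\|\sup_{r\ge1}\beta_r|f|\|_p\le Cq\|f\|_p$ when $1/p+1/q=1$. Since $\int W|f|\,d\mu\le\int_E\sup_{r\ge1}\beta_r|f|\,d\mu$, duality gives $\|W\|_q\le Cq\,\mu(E)^{1/q}$. Take $q=2$ for the first claim and use Chebyshev's inequality for the second.
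\end{proof}

\begin{lem}\label{lem:bounded}
If $f$ is bounded, then $\nu_rf\to\E f$ almost everywhere.
\end{lem}

\begin{proof}
The measure $\sigma^\omega_{r,\epsilon}$ is a combination of $\beta^\omega_{r+\epsilon}$ and $\beta^\omega_r$ whose coefficients have sum one and stay bounded as $r\to\infty$. So it suffices to treat $\beta_r^\omega$. We may assume $\E f=0$. By Lemma \ref{lem:rot},
$$\beta_r^\omega f(x)=\frac1{v(r)}\int_0^r\!\int_{K\times K}f\big((ku_{t(s)}k')^{-1}x\big)\,\omega(kw_s,w_s'k')\,dk\,dk'\,J(s)\,ds .$$
As $s\to\infty$, the densities $\omega(kw_s,w'_sk')$ converge in $L^1(K\times K)$. Replacing them by their limit changes the expression by $o(1)\|f\|_\infty$.

By the Howe--Moore theorem \cite{HM}, an $L^2$ function invariant under the unbounded subgroup $\{u_t\}$ is $G$-invariant. Birkhoff's and Fubini's theorems therefore show that for almost every $x$ and almost every $(k,k')$,
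$$\psi(s):=\int_0^{t(s)}f\big((ku_tk')^{-1}x\big)\,dt=o(e^{s/2}).$$
The function $J/t'$ and its derivative are $O(e^{(h-1/2)s})$. Integrating by parts,
$$\int_0^rf\big((ku_{t(s)}k')^{-1}x\big)J(s)\,ds=\int_0^r\psi'(s)\frac{J(s)}{t'(s)}\,ds=o(e^{hr}).$$
Dominated convergence on $K\times K$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:reduce}
Let $\Theta(t)=t$ or $\Theta(t)=\Phi(t)$. Suppose that in a given action
$$\mu\{\M f>\lambda\}\le C_0\int\Theta(|f|/\lambda)\,d\mu$$
for all $f$ and $\lambda>0$. Then $\sup_{r\geq1}\nu_r|f|$ satisfies the same inequality with constant $C(G,\omega,\epsilon)C_0$, and $\nu_rf\to\E f$ almost everywhere whenever $\Theta(|f|)$ is integrable.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:dom} and $\Theta(2t)\le C\Theta(t)$. For the second, put $f^T=f\one_{\{|f|>T\}}$. By Lemma \ref{lem:bounded},
$$\limsup_{r\to\infty}|\nu_rf-\E f|\le C(G,\omega,\epsilon)\,\M f^T+\E|f^T|\quad\text{a.e.}$$
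The right side tends to zero in measure as $T\to\infty$.
\end{proof}

\subsection{Radial averages in unitary representations}

We use the following facts about spherical functions; see \cite[Ch.~IV]{He}, and \cite{N94,NS} for their role in ergodic theory. For $\xi\ge0$, let $\varphi_\xi$ be the smooth even solution of
$$\varphi''+(J'/J)\varphi'+\xi\varphi=0,\qquad\varphi(0)=1 .$$
In a unitary representation $\pi$ of $G$, the Casimir element defines a nonnegative self-adjoint operator $\Delta$ on the $K$-fixed vectors. It is normalized to be the Laplacian on functions on $S$. The operator $\pi(m_K*\delta_{a_t}*m_K)$ equals $\varphi_\Delta(t)$ on the $K$-fixed vectors and vanishes on their orthogonal complement.

Write $\xi=h^2/4-s^2$. By Harish-Chandra's integral formula, $\varphi_\xi(t)$ is a positive, even, convex function of $s\in\R$, and for imaginary $s$ it is dominated by its value at $s=0$. Thus
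\begin{equation}\label{eq:mono}
|\varphi_{\xi'}|\le\varphi_\xi\le1\qquad\text{if }0\le\xi\le\min(\xi',h^2/4).
\end{equation}

Let $\xi_0=\frac14(h-\frac14)$. For $\xi\le\xi_0$ define $\delta(\xi)\in[0,\frac14]$ by $\delta(h-\delta)=\xi$, and for $\xi>\xi_0$ put $\delta(\xi)=\frac14$. Then $\delta$ is nondecreasing and
\begin{equation}\label{eq:delta}
\min(\xi/h,1/4)\le\delta(\xi)\le2\xi .
\end{equation}

\begin{lem}\label{lem:spec}
Let $\eta_n=\beta_n$ for all $n$, or $\eta_n=\sigma_n$ for all $n$. There is a bounded Borel function $Q\ge0$ on $[0,\infty)$, with $Q(\xi)\to Q(0)=1$ as $\xi\to0$, such that in every unitary representation
$$\pi(\eta_n)=Qe^{-nD}+R_n,\qquad\|R_n\|\le Ce^{-n/4}\qquad(n\ge1).$$
Here $Q=Q(\Delta)$ and $D=\delta(\Delta)$ on the $K$-fixed vectors, while $Q=0$ and $D=\frac14$ on their orthogonal complement.
\end{lem}

\begin{proof}
Let $\xi\le\xi_0$, and write $\varphi=\varphi_\xi$ and $\delta=\delta(\xi)$. All estimates below are uniform in $\xi$. From $(J\varphi')'=-\xi J\varphi$ we get $|\varphi'|\le\xi v/J\le C$. By \eqref{eq:J}, the function $y=\varphi'+\delta\varphi$ satisfies
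$$y'+(h-\delta)y=(h-J'/J)\varphi'=O(e^{-2t})\qquad(t\ge1).$$
Since $h-\delta\ge3/4$, this gives $y=O(e^{-t/2})$. Now $(e^{\delta t}\varphi)'=e^{\delta t}y$, so $e^{\delta t}\varphi(t)$ converges uniformly to a limit $b(\xi)$, and
$$\varphi(t)=b(\xi)e^{-\delta t}+O(e^{-t/2}).$$
The function $b$ is continuous and nonnegative, and $b(0)=1$. Integrating,
$$\int_0^r\varphi J\,dt=\frac{c_Jb(\xi)}{h-\delta}\,e^{(h-\delta)r}+O(e^{(h-1/2)r}).$$
The case $\xi=0$ is a formula for $v(r)$. It follows that $\widehat\eta_n(\xi):=\int\varphi_\xi(|g|)\,d\eta_n(g)$ equals $Q(\xi)e^{-\delta n}+O(e^{-n/2})$, where
$$Q(\xi)=\frac{h\,b(\xi)}{h-\delta}\ \text{ for balls},\qquad Q(\xi)=\frac{h\,b(\xi)}{h-\delta}\cdot\frac{1-e^{\delta-h}}{1-e^{-h}}\ \text{ for shells}.$$
For $\xi>\xi_0$ put $Q(\xi)=0$. There \eqref{eq:mono} gives $|\widehat\eta_n(\xi)|\le\widehat\eta_n(\xi_0)\le Ce^{-n/4}$. Apply the spectral theorem.
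\end{proof}

\section{A maximum principle: shadows in hyperbolic space}\label{sec:max}

\subsection{The potential of a labelled set}

\begin{defn}
A {\bf labelled set} is a Borel set $F\subset X$ with a Borel partition $F=\bigsqcup_{n\ge1}F_n$ having finitely many nonempty parts. Its {\bf labels} are the $n$ with $F_n\neq\emptyset$. Its {\bf potential} is the function $P$ on $F$ given by
$$P(x)=\sum_{n\ge m}\beta_{n-m+5}\one_{F_n}(x)\qquad\text{for }x\in F_m .$$
\end{defn}

\begin{prop}[Maximum principle]\label{prop:max}
Let $F$ be a labelled set, let $\Lambda>0$, and put $F_n'=F_n\cap\{P\le\Lambda\}$. Then $\sum_n\sigma_n\one_{F'_n}\le C\Lambda$ everywhere on $X$. Consequently, for every $f\ge0$,
\begin{equation}\label{eq:max}
\sum_n\int_{F_n'}\sigma_nf\,d\mu\le C\Lambda\|f\|_1 .
\end{equation}
\end{prop}

The proof is a Vitali selection among shadows. The {\bf shadow} of $g\in G$ is the closed set
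$$\Sh(g)=\{k\in K: d(ka_to,go)\le1\text{ for some }t\ge0\}.$$
We need two familiar properties of these sets.

\begin{lem}\label{lem:shadow}
Let $g\in\Sigma_m$ and $g'\in\Sigma_n$, with $m\le n$.
\begin{enumerate}
\item $m_K(\Sh(g))\ge ce^{-hm}$.
\item If $\Sh(g)$ meets $\Sh(g')$, then $g'\in gB_{n-m+5}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $t\geq0$ and $ka_tk'\in gB_1$, then $k\in\Sh(g)$ and $t\le m+1$. Hence $v(1)\le m_K(\Sh(g))\,v(m+1)$, which gives (1). In (2), there are $k\in K$ and $t,t'\ge0$ with $d(ka_to,go)\le1$ and $d(ka_{t'}o,g'o)\le1$. Then $t$ is within $1$ of $|g|$ and $t'$ is within $1$ of $|g'|$. So
$$d(go,g'o)\le2+|t-t'|\le4+\big||g'|-|g|\big|\le n-m+5 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:max}]
Fix $x\in X$ and let $E_n=\{g\in\Sigma_n:g^{-1}x\in F'_n\}$. Then
$$\sum_n\sigma_n\one_{F_n'}(x)\le C\sum_ne^{-hn}m_G(E_n).$$
For $g\in E_m$, left invariance of $m_G$ gives
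$$\Lambda\ge P(g^{-1}x)\ge\sum_{n\ge m}\frac{m_G(E_n\cap gB_{n-m+5})}{v(n-m+5)} .$$
Together with Lemma \ref{lem:shadow}(1), this yields
\begin{equation}\label{eq:local}
\sum_{n\ge m}e^{-hn}m_G(E_n\cap gB_{n-m+5})\le C\Lambda e^{-hm}\le C\Lambda\,m_K(\Sh(g)).
\end{equation}

For $m=1,2,\dots$ in turn, choose a maximal subset $T_m\subset E_m$ whose shadows are disjoint from each other and from all shadows chosen earlier. Each $T_m$ is finite by Lemma \ref{lem:shadow}(1). By maximality, the shadow of any $g'\in E_n$ meets the shadow of some $g\in T_m$ with $m\le n$. Then $g'\in gB_{n-m+5}$ by Lemma \ref{lem:shadow}(2). Summing \eqref{eq:local} over the chosen elements, we obtain
$$\sum_ne^{-hn}m_G(E_n)\le C\Lambda\sum_m\sum_{g\in T_m}m_K(\Sh(g))\le C\Lambda .$$
This is the first claim. Inequality \eqref{eq:max} follows because $\sigma_n$ is self-adjoint.
\end{proof}

\subsection{Proof of the $L^1$ ergodic theorem in the presence of a spectral gap}

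The measure $\beta_1$ is symmetric and absolutely continuous, and its support is a generating neighborhood of the identity. So an action has a spectral gap if and only if $\|\beta_1-\E\|<1$ on $L^2(X,\mu)$. If $G$ has property (T), this norm is bounded away from $1$ uniformly over all actions (see \cite{BHV}).

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We have $\widehat\beta_1(\xi)\to1$ as $\xi\to0$. Hence $\Delta\ge\xi_1$ on the $K$-fixed vectors in $\ker\E$, where $\xi_1>0$ depends only on $G$ and on a lower bound for $1-\|\beta_1-\E\|$. By Lemma \ref{lem:spec}, $\|\beta_n-\E\|\le Ce^{-\delta(\xi_1)n}$. Thus
$$\Lambda_0:=1+\sum_{n\ge5}\|\beta_n-\E\|$$
is finite, and it is bounded independently of the action if $G$ has property (T). For any labelled set $F$, the Cauchy--Schwarz inequality gives
\begin{align*}
\int_FP\,d\mu&=\sum_{m\le n}\langle\beta_{n-m+5}\one_{F_n},\one_{F_m}\rangle\\
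&\le\langle\E\one_F,\one_F\rangle+\sum_{i\ge0}\|\beta_{i+5}-\E\|\sum_m\mu(F_{m+i})^{1/2}\mu(F_m)^{1/2}\le\Lambda_0\,\mu(F).
\end{align*}
So $P\le2\Lambda_0$ on at least half of $F$.

Given $f\ge0$ and $N\geq1$, let $F=\{\max_{n\le N}\sigma_nf>\lambda\}$, and label each point by the least $n$ with $\sigma_nf>\lambda$. Then \eqref{eq:max} gives $\lambda\mu(F)/2\le C\Lambda_0\|f\|_1$. Let $N\to\infty$ and apply Lemma \ref{lem:reduce}.
\end{proof}

\section{Ergodic theorems in $L\log\log L$ for general actions}\label{sec:loglog}

In this section the action is arbitrary. For $j\ge1$ consider the set of radii
$$\cR_j=\{i2^a: i,a\in\Z,\ 1\le i\le2^{2j+3},\ a\ge0\},$$
and put $\M_jf=\sup_{n\in\cR_j}\sigma_n|f|$. The set $\cR_j$ contains all positive integers up to $4^{j+1}$. If $T\ge4^{j+1}$ is a power of two, then $\cR_j\cap[T,2T]$ divides $[T,2T]$ into $4^{j+1}$ equal parts. In particular, each block $I_a=[2^a,2^{a+1})\cap\Z$ contains at most $4^{j+1}$ elements of $\cR_j$.

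We will twice expand the semigroup of Lemma \ref{lem:spec} around a point $t_0>0$:
\begin{equation}\label{eq:taylor}
e^{-tD}=\sum_{i\ge0}(1-t/t_0)^i\,\rho_i(t_0D),\qquad\rho_i(s)=\frac{s^ie^{-s}}{i!}.
\end{equation}
Here $0\le\rho_i\le1$ on $[0,\infty)$. For $i\ge1$ the function $\rho_i$ is unimodal and $\int_0^\infty\rho_i(s)\,ds/s=1/i$. Comparing the sum with the integral gives
\begin{equation}\label{eq:square}
\sum_{a\in\Z}\rho_i(2^as)^2\le\sum_{a\in\Z}\rho_i(2^as)\le3\qquad(i\ge1,\ s\ge0).
\end{equation}

\subsection{From all radii to sparse sets of radii}

The next lemma combines a square function of the kind used by Stein \cite{St} with polynomial approximation.

\begin{lem}\label{lem:sample}
For $j\geq1$ and $0\le f\in L^2(X,\mu)$ there is a function $Y\ge0$ such that
$$\M f\le2\,\M_jf+Y\quad\text{a.e.},\qquad\|Y\|_2\le C\exp(-2^j)\|f\|_2 .$$
\end{lem}

\begin{proof}
Write $\sigma_n=Qe^{-nD}+R_n$ as in Lemma \ref{lem:spec}. Let $T$ range over the powers of two with $T\ge4^{j+1}$, and put
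$$f_{T,i}=\rho_i\big(\tfrac32TD\big)Qf,\qquad p_T(t)=\sum_{i\le2^j}\Big(1-\frac{2t}{3T}\Big)^if_{T,i}.$$
By \eqref{eq:square} and the spectral theorem, for $i\ge1$,
$$\big\|\sup_T|f_{T,i}|\big\|_2^2\le\sum_T\|f_{T,i}\|_2^2\le C\|f\|_2^2 .$$
On $[T,2T]$ we have $|1-2t/(3T)|\le1/3$. So by \eqref{eq:taylor}, almost everywhere, for every $T$ and every integer $n\in[T,2T]$,
$$|\sigma_nf-p_T(n)|\le Y_0:=\sum_{i>2^j}3^{-i}\sup_{T'}|f_{T',i}|+\sum_{n'\ge4^{j+1}}|R_{n'}f| .$$
The bounds above give $\|Y_0\|_2\le C\exp(-2^j)\|f\|_2$.

Markov's inequality states that a polynomial $p$ of degree at most $d$ on an interval of length $T$ satisfies $\max|p'|\le2d^2T^{-1}\max|p|$. At each point of $X$, $p_T$ is a polynomial of degree at most $2^j$. Every $t\in[T,2T]$ is within $T/(8\cdot4^j)$ of $\cR_j\cap[T,2T]$. Hence
$$\max_{[T,2T]}|p_T|\le\max_{\cR_j\cap[T,2T]}|p_T|+\frac14\max_{[T,2T]}|p_T| ,$$
and so $\max_{[T,2T]}|p_T|\le2(\M_jf+Y_0)$. It follows that $\sigma_nf\le2\M_jf+3Y_0$ for all $n\ge4^{j+1}$. Smaller $n$ belong to $\cR_j$. Take $Y=3Y_0$.
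\end{proof}

\subsection{Potentials for sparse sets of radii}

\begin{prop}\label{prop:tail}
There is $C_1=C_1(G)$ such that for every $j\ge1$ and every labelled set $F$ with labels in $\cR_j$,
$$\mu\{x\in F:P(x)>C_1j\}\le\frac{\mu(F)}{4j^2}.$$
\end{prop}

Write $F^{(a)}=\bigcup_{n\in I_a}F_n$. The following lemma controls the interaction between labels of very different sizes.

\begin{lem}\label{lem:far}
Let $F$ be a labelled set and $b\ge3$. There is a function $Z_b\geq0$ with $\|Z_b\|_2^2\le C\mu(F^{(b)})$ such that almost everywhere, for all integers $1\le m\le2^{b-2}$,
$$\Big|\sum_{n\in I_b}(\beta_{n-m+5}-\beta_{n+5})\one_{F_n}\Big|\le m2^{-b}Z_b .$$
\end{lem}

\begin{proof}
Write $\beta_n=Qe^{-nD}+R_n$. Put $T=2^b$, $t_0=3T/2$ and $z_n=1-n/t_0$, so that $|z_n|\le1/3$ for $n\in I_b$. By \eqref{eq:taylor} and the binomial theorem,
$$e^{-(n-m)D}-e^{-nD}=\sum_{i\ge l\ge1}\binom il\Big(\frac m{t_0}\Big)^lz_n^{\,i-l}\rho_i(t_0D).$$
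Since $m/t_0\le1/6$, we have $(m/t_0)^l\le(4m/T)\,6^{-l}$. So the required inequality holds with
\begin{align*}
Z_b={}&4\sum_{i\ge l\ge1}\binom il6^{-l}\Big|Qe^{-5D}\rho_i(t_0D)\sum_{n\in I_b}z_n^{\,i-l}\one_{F_n}\Big|\\
&+T\sum_{1\le m\le T/4}\ \sum_{n\in I_b}\big|(R_{n-m+5}-R_{n+5})\one_{F_n}\big| .
\end{align*}
The sets $F_n$ are disjoint, so $\|\sum_{n\in I_b}z_n^{\,i-l}\one_{F_n}\|_2\le3^{l-i}\mu(F^{(b)})^{1/2}$. Therefore
$$\|Z_b\|_2\le C\Big(\sum_{i\ge1}\big(\tfrac16+\tfrac13\big)^i+T^3e^{-3T/16}\Big)\mu(F^{(b)})^{1/2}\le C\mu(F^{(b)})^{1/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
For $m\in I_a$ and $x\in F_m$, split $P(x)=P'(x)+P''(x)$, where $P'$ contains the terms with $n<2^{a+3}$ and $P''$ contains the others.

For each fixed $m\in I_a$, Lemma \ref{lem:exp} with $q=10j$ gives
$$\mu\Big\{\sum_{m\le n<2^{a+3}}\beta_{n-m+5}\one_{F_n}>Cj\Big\}\le e^{-10j}\mu\big(F^{(a)}\cup F^{(a+1)}\cup F^{(a+2)}\big).$$
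There are at most $4^{j+1}$ labels in $I_a$. Summing over them and over $a$,
$$\mu\{x\in F:P'(x)>Cj\}\le3\cdot4^{j+1}e^{-10j}\mu(F)\le\frac{\mu(F)}{8j^2}.$$

If $m\in I_a$, then $m\le2^{b-2}$ for all $b\ge a+3$, and $\sum_{b\ge a+3}m2^{-b}\le1$. So by Lemma \ref{lem:far}, almost everywhere on $F$,
$$P''\le\sum_n\beta_{n+5}\one_{F_n}+\sup_bZ_b .$$
The first term has $L^2$ norm at most $C\mu(F)^{1/2}$ by Lemma \ref{lem:exp}. So does the second, because $\sum_b\|Z_b\|_2^2\le C\mu(F)$. Chebyshev's inequality now gives $\mu\{x\in F:P''(x)>Cj\}\le\mu(F)/(8j^2)$ for a suitable $C$. Adding the two estimates proves the proposition.
\end{proof}

\subsection{Proof of the ergodic theorem in $L\log\log L$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:reduce}, homogeneity and the inequality $\Phi(6t)\le C\Phi(t)$, it suffices to prove
\begin{equation}\label{eq:goal}
\mu\{\M f>6\}\le C\int\Phi(f)\,d\mu\qquad\text{for }0\le f\in L\log\log L .
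\end{equation}
For $j\ge1$, let $f_j$ equal $f$ where $\exp(2^{j-1})<f\le\exp(2^j)$, and zero elsewhere. Then
$$f\le e+\sum_jf_j,\qquad\sum_jj\|f_j\|_1\le C\int\Phi(f)\,d\mu,\qquad\|f_j\|_2\le\exp(2^{j-1})\|f\|_1^{1/2}.$$
Apply Lemma \ref{lem:sample} to $f_j$ with parameter $j$, and call the resulting error $Y_j$. We get
\begin{equation}\label{eq:split}
\M f\le e+2\sum_j\M_jf_j+\sum_jY_j .
\end{equation}
Since $\|Y_j\|_2\le C\exp(-2^{j-1})\|f\|_1^{1/2}$, we have
\begin{equation}\label{eq:err}
\mu\Big\{\sum_jY_j>1\Big\}\le\Big(\sum_j\|Y_j\|_2\Big)^2\le C\|f\|_1 .
\end{equation}

Fix $N\geq1$, and put
$$\phi_j=\max_{n\in\cR_j,\ n\le N}\sigma_nf_j,\qquad F=\Big\{\sum_{j\le N}\phi_j>1\Big\}.$$
For each $j\le N$, label the points of $F$ by the least $n\in\cR_j$ at which the maximum defining $\phi_j$ is attained. Let $P_j$ be the potential of this labelling, and let
$$F'=\{x\in F:P_j(x)\le C_1j\text{ for all }j\le N\}.$$
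Since $\sum_j1/(4j^2)<1/2$, Proposition \ref{prop:tail} gives $\mu(F')\ge\mu(F)/2$. Applying \eqref{eq:max} to each labelling separately,
$$\frac{\mu(F)}2\le\mu(F')\le\sum_{j\le N}\int_{F'}\phi_j\,d\mu\le C\sum_jj\|f_j\|_1\le C\int\Phi(f)\,d\mu .$$
Letting $N\to\infty$ gives $\mu\{\sum_j\M_jf_j>1\}\le C\int\Phi(f)\,d\mu$. As $e+2+1<6$, this bound together with \eqref{eq:split} and \eqref{eq:err} proves \eqref{eq:goal}.
\end{proof}

\section{Divergence for real and complex hyperbolic spaces}\label{sec:sharp}

In this section $G$ is locally isomorphic to $SO(\ell,1)$ or $SU(\ell,1)$, with $\ell\ge2$. An action of the adjoint group is also an action of $G$, with the same radial averaging operators. So until the last paragraph of the proof of Theorem \ref{thm:sharp} we assume that $G$ has trivial center. Constants may now depend on the lattice and the auxiliary objects fixed below.

\subsection{Lattices with an infinite cyclic quotient}

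We use two known results.
\begin{itemize}
\item (Lubotzky \cite{Lu}.) The group $SO(\ell,1;\Z)$ has a subgroup of finite index which maps onto a nonabelian free group.
\item (Shimura \cite{Sh}, extending Kazhdan's theorem \cite{Ka} on the cocompact case.) The special unitary group of a Hermitian form of signature $(\ell,1)$ over an imaginary quadratic field has an arithmetic subgroup with positive first Betti number.
\end{itemize}
These lattices are non-uniform, and they have neat subgroups of finite index. For a neat subgroup $\Gamma$, the manifold $\Gamma\backslash S$ is the union of a compact set and finitely many disjoint cusps. The stabilizer of each cusp is a cocompact lattice in a horospherical subgroup $N$, and the cross-section at depth $s$ has volume proportional to $e^{-hs}$. By Malcev's theorem, a homomorphism from a lattice in $N$ to $\R$ extends uniquely to a continuous homomorphism on $N$. See \cite{Ra} for these facts.

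\begin{lem}\label{lem:lattice}
There are a torsion-free non-uniform lattice $\Gamma<G$ and a surjective homomorphism $\chi:\Gamma\to\Z$ such that:
\begin{enumerate}
\item $\chi$ vanishes on the stabilizer of some cusp;
\item there is a smooth $\zeta:S\to\R$ with $\zeta(\gamma p)=\zeta(p)+\chi(\gamma)$ for $\gamma\in\Gamma$, and $\int_{\Gamma\backslash S}|\nabla\zeta|^2<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
{\it Part (1), real case.} Take a neat lattice $\Gamma_1$ as above which maps onto a nonabelian free group $\mathbb F$. Its cusp stabilizers are abelian, so their images are cyclic. Up to conjugacy the nontrivial images are $\langle x_1\rangle,\dots,\langle x_k\rangle$. By residual finiteness there is a normal subgroup $\mathbb F'\le\mathbb F$ of finite index $I$ such that each $x_i$ has order greater than $k$ in $\mathbb F/\mathbb F'$.

The intersections of $\mathbb F'$ with the conjugates of the groups $\langle x_i\rangle$ are cyclic. They fall into at most $kI/(k+1)<I$ conjugacy classes in $\mathbb F'$, while $\mathbb F'$ has rank at least $I+1$. So some surjection $\mathbb F'\to\Z$ kills all of them. Pull it back to the preimage $\Gamma$ of $\mathbb F'$. The resulting $\chi$ vanishes on every cusp stabilizer.

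{\it Part (1), complex case.} We use the action of the commensurator on virtual cohomology, as in \cite{Ag}. Let $\mathbf G$ be the special unitary group of the form
$$\ii(z_0\bar z_\ell-z_\ell\bar z_0)+|z_1|^2+\dots+|z_{\ell-1}|^2$$
over $\Q(\ii)$, and let $N$ be the unipotent radical of the stabilizer of the $z_0$-axis in $\mathbf G(\R)$. Let $\cH$ be the direct limit of the spaces $\Hom(\Gamma,\Q)$ over the arithmetic subgroups $\Gamma<\mathbf G(\Q)$. By Shimura's theorem, $\cH\ne0$. The group $\mathbf G(\Q)$ acts on $\cH$ by conjugation. Restriction to $\Gamma\cap N$, followed by Malcev's extension, defines a linear map $\cH\to\Hom(N,\R)$. This map is equivariant under the normalizer of $N$ in $\mathbf G(\Q)$.

Suppose that it is injective. Then $N\cap\mathbf G(\Q)$ acts trivially on $\cH$, and so do all its conjugates. The copy of $SL_2(\Q)$ acting on $(z_0,z_\ell)$ is generated by conjugates of its upper unipotent subgroup, which lies in $N$. Hence $\operatorname{diag}(2,1,\dots,1,\frac12)$ acts trivially on $\cH$. But this element acts on $N/[N,N]\cong\C^{\ell-1}$ as multiplication by $2$, so it fixes no nonzero element of $\Hom(N,\R)$. This contradicts $\cH\ne0$.

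So the map has a nonzero kernel. Represent a nonzero element of the kernel on a neat subgroup $\Gamma$, which embeds in $G$. Since $\Gamma$ is finitely generated, a rational multiple $\chi$ of this element has image $\Z$.

{\it Part (2).} Smooth functions with the required equivariance exist by de Rham's theorem, and they can be patched by $\Gamma$-invariant partitions of unity. So it suffices to find one with square-integrable gradient on each cusp. In the real case take a constant on a horoball covering the cusp.

In the complex case, use coordinates $(n,s)\in N\times[0,\infty)$ on such a horoball, where $s$ is the depth. Take $\zeta(n,s)=\tilde\chi(n)$, where $\tilde\chi$ is the Malcev extension of $\chi|_{\Gamma\cap N}$. The left-invariant form $d\tilde\chi$ vanishes on the root space of $2\alpha$, which is the Lie algebra of $[N,N]$. Lengths in the root space of $\alpha$ are scaled by $e^{-s}$ at depth $s$. So $|\nabla\zeta|\le Ce^s$. Since $h=2\ell\ge4$, the integral $\int_0^\infty e^{2s}e^{-hs}\,ds$ is finite.
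\end{proof}

Fix $\Gamma$, $\chi$ and $\zeta$ as in the lemma, and put $M=\Gamma\backslash S$. Fix also a closed horoball $H$ whose stabilizer $\Gamma_0$ lies in $\ker\chi$, such that $\Gamma_0\backslash H$ is a cusp and the translates $\gamma H$, $\gamma\in\Gamma/\Gamma_0$, are disjoint. After conjugating $\Gamma$ we may assume $o\in\partial H$.

\subsection{Counting lattice points with a given value of $\chi$}

The next estimate is the lower bound in a local limit theorem. The method of twisted Laplacians comes from the counting of closed geodesics in homology classes \cite{PS,Ep}.

\begin{prop}\label{prop:count}
There are $c_0>0$ and $n_0\geq1$ such that for all integers $n\ge n_0$ and $|z|\le c_0\sqrt n$,
$$\#\{\gamma\in\Gamma:|\gamma|\le n,\ \chi(\gamma)=z\}\ge c_0\,\frac{e^{hn}}{\sqrt n}.$$
\end{prop}

\begin{proof}
For $|\theta|\le\pi$, let $\pi_\theta$ be the unitary representation of $G$ induced from the character $e^{\ii\theta\chi}$. Its $K$-fixed vectors are the functions $\phi$ on $S$ with $\phi(\gamma p)=e^{\ii\theta\chi(\gamma)}\phi(p)$ and $\|\phi\|^2=\vol(M)^{-1}\int_M|\phi|^2<\infty$. On them $\pi_\theta(\beta_n)$ is the average over balls of radius $n$. The operator $\Delta=\Delta_\theta$ has quadratic form $\cE(\phi)=\vol(M)^{-1}\int_M|\nabla\phi|^2$. As $M$ is complete, the form domain consists of all such $\phi$ with $\cE(\phi)<\infty$.

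{\it Step 1: $\Delta_\theta\ge c\theta^2$.} The essential spectrum of $M$ lies in $[h^2/4,\infty)$, so $0$ is a simple isolated eigenvalue of the Laplacian on $M$. Let $\|\phi\|=1$. The function $|\phi|$ descends to $M$ and has energy at most $\cE(\phi)$, so $\||\phi|-1\|^2\le C\cE(\phi)$. Let $B=B(o,1)$. If $\cE(\phi)$ is below a small constant, it follows that $\int_B|\phi|^2\ge c$. Fix $\gamma_1$ with $\chi(\gamma_1)=1$. The Poincar\'e inequality on a ball containing $B\cup\gamma_1B$ gives
$$|e^{\ii\theta}-1|^2\int_B|\phi|^2=\int_B|\phi\circ\gamma_1-\phi|^2\le C\cE(\phi).$$
Thus $\cE(\phi)\ge c\theta^2$. If $\cE(\phi)$ is not small, this inequality is trivial. By Lemma \ref{lem:spec} and \eqref{eq:delta},
\begin{equation}\label{eq:upper}
\|\pi_\theta(\beta_n)\|\le Ce^{-c\theta^2n}\qquad(|\theta|\le\pi).
\end{equation}

{\it Step 2: a test vector.} Choose a bounded Borel set $\Omega\subset S$ which projects injectively onto a subset of $M$ of volume at least $0.99\vol(M)$. Put $\phi_\theta=\sum_\gamma e^{\ii\theta\chi(\gamma)}\one_{\gamma\Omega}$. Then
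$$\widehat p_n(\theta):=\langle\pi_\theta(\beta_n)\phi_\theta,\phi_\theta\rangle=\sum_{z\in\Z}p_n(z)e^{\ii z\theta},$$
where
\begin{equation}\label{eq:pn}
p_n(z)=\frac1{\vol(M)\,v(n)}\sum_{\chi(\gamma)=z}(\vol\times\vol)\{(p,q)\in\Omega^2:d(p,\gamma q)\le n\}.
\end{equation}
The unit vector $e^{\ii\theta\zeta}$ has energy $\cE_0\theta^2$, where $0<\cE_0<\infty$ by Lemma \ref{lem:lattice}(2). So its spectral measure for $\Delta_\theta$ gives mass at least $1/2$ to $[0,2\cE_0\theta^2]$. For small $\theta$,
$$\|\phi_\theta-e^{\ii\theta\zeta}\|\le\tfrac1{10}+|\theta|\sup_\Omega|\zeta|\le\tfrac14 .$$
Hence the spectral measure of $\phi_\theta$ gives mass at least $1/16$ to the same interval.

If $n$ is large and $|\theta|\le n^{-1/2}$, then $Q(\xi)e^{-n\delta(\xi)}\ge\frac12e^{-4\cE_0}$ on this interval, by \eqref{eq:delta}. Since $Q\ge0$ everywhere, Lemma \ref{lem:spec} shows that for large $n$,
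\begin{equation}\label{eq:lower}
\widehat p_n(\theta)\ge c\quad\text{if }|\theta|\le n^{-1/2},\qquad\widehat p_n(\theta)\ge-Ce^{-n/4}\quad\text{for all }\theta .
\end{equation}

{\it Step 3: Fourier inversion.} By \eqref{eq:lower}, $p_n(0)\ge cn^{-1/2}$ for large $n$. By \eqref{eq:upper},
$$|p_n(z)-p_n(0)|\le C|z|\int_{-\pi}^\pi|\theta|e^{-c\theta^2n}\,d\theta\le\frac{C|z|}n .$$
So $p_n(z)\ge cn^{-1/2}$ for large $n$ and $|z|\le c\sqrt n$. Each term of the sum in \eqref{eq:pn} is at most $\vol(\Omega)^2$, and it vanishes unless $|\gamma|\le n+2\sup_{p\in\Omega}d(p,o)$. The proposition follows after shifting $n$ by a constant.
\end{proof}

\subsection{Delays in the cusps and proof of the divergence theorem}

We need a bound for the convolution of two balls. Put $\kappa_n=\sum_{i=1}^ne^{-h(n-i)/2}\sigma_i$, so that $\kappa_n|f|\le C\,\M f$.

\begin{lem}\label{lem:conv}
For integers $a,b\ge1$ we have $\beta_a*\beta_b\le C\kappa_{a+b}$.
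\end{lem}

\begin{proof}
Let $s=|g|\le a+b$. We claim that $B(o,a)\cap B(go,b)$ lies in a ball of radius $(a+b-s)/2+C$. If $|a-b|>s$, the smaller of the two balls will do. Otherwise let $q$ be the point of the segment $[o,go]$ at distance $(a-b+s)/2$ from $o$. For $p$ in the intersection, the four-point inequality in the Gromov hyperbolic space $S$ gives
$$d(p,q)+s\le\max\{d(p,o)+d(q,go),\ d(p,go)+d(q,o)\}+C\le\tfrac12(a+b+s)+C,$$
which proves the claim. So the density of $\beta_a*\beta_b$ at $g$ is
$$\frac{m_G(B_a\cap gB_b)}{v(a)v(b)}\le Ce^{-h(a+b-s)/2}e^{-hs}.$$
It vanishes when $|g|>a+b$. This is the required bound.
\end{proof}

Let $\Z_2$ be the group of $2$-adic integers. Let $\Gamma$ act on $G\times\Z_2$ by $\gamma(g,y)=(\gamma g,y-\chi(\gamma))$, and put
$$X=\Gamma\backslash(G\times\Z_2).$$
Give $X$ the probability measure $\mu$ induced by the product of Haar measures, and let $G$ act by $g'[g,y]=[gg'^{-1},y]$. This action is ergodic, since $\Z$ is dense in $\Z_2$. We identify $K$-invariant functions on $X$ with $\Gamma$-invariant functions on $S\times\Z_2$. Radial averages act on these by averaging in the first variable.

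Write $y=\sum_{i\ge0}y_i2^i$ with $y_i\in\{0,1\}$. Fix an integer $L$ with $2L/3\ge\max(n_0,4/c_0^2)$, and define the {\bf delay}
$$\tau_j(y)=L\sum_{i<j}y_i4^i\qquad(j\ge1).$$
The scaling, $2^i$ in space against $4^i$ in time, is that of the Cantor-type polar sets for the heat equation (compare \cite{TW}).

Let $H(t)$ be the set of points of $H$ at distance at least $t$ from $\partial H$, and for $z\in\Z$ let $H_z(t)=\bigcup_{\chi(\gamma)=z}\gamma H(t)$. Because $\chi$ vanishes on $\Gamma_0$, the sets $H_z(0)$ are disjoint. Put
$$\psi_{z,t}=e^{ht}\one_{H_z(t)},\qquad f_j(p,y)=\sum_{z\in\Z}\psi_{z,\tau_j(y+z)}(p).$$
The function $f_j$ is $\Gamma$-invariant, since $\gamma H_z(t)=H_{z+\chi(\gamma)}(t)$.

\begin{prop}\label{prop:example}
We have $\|f_j\|_1\le C$ and $0\le f_j\le\exp(hL4^j)$. Moreover,
$$\liminf_{j\to\infty}\frac{\M f_j}j>0\quad\text{almost everywhere.}$$
\end{prop}

\begin{proof}
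The pointwise bound follows from disjointness and $\tau_j\le L4^j$. Unfolding the integral,
$$\|f_j\|_1=\frac1{\vol(M)}\int_{\Z_2}e^{h\tau_j(y)}\vol\big(\Gamma_0\backslash H(\tau_j(y))\big)\,dy\le C .$$

Let $t\ge0$ be an integer, let $\chi(\gamma)=z$, and let $q\in B(\gamma o,1)$. Consider the point at distance $t+1$ from $\gamma o$ on the ray towards the center of $\gamma H$. The unit ball around it lies both in $\gamma H(t)$ and in $B(q,t+3)$. Hence $\beta_{t+3}\psi_{z,t}(q)\ge e^{ht}v(1)/v(t+3)\ge c$. The balls $B(\gamma o,1)$ have bounded overlap, so
$$\beta_{t+3}\psi_{z,t}\ge c\sum_{\chi(\gamma)=z}\one_{B(\gamma o,1)} .$$
Fix $p\in S$ and an integer $R\ge d(p,o)+1$. If $|\gamma|\le l$, then $B(\gamma o,1)\subset B(p,l+R)$. By Lemma \ref{lem:conv} and Proposition \ref{prop:count}, for integers $l\geq n_0$ and $|z|\le c_0\sqrt l$,
\begin{equation}\label{eq:source}
\kappa_{l+t+R+3}\,\psi_{z,t}(p)\ge c\,\beta_{l+R}\beta_{t+3}\psi_{z,t}(p)\ge\frac{ce^{-hR}}{\sqrt l}.
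\end{equation}

Now fix $y\in\Z_2$ and put $n=\tau_j(y)+R+3$. For each $i<j$ with $y_i=1$, let $A_i$ be the set of $z\in\Z$ such that $y+z$ has digit $0$ in place $i$ and agrees with $y$ in all higher places. The sets $A_i$ are disjoint, and $\#A_i=2^i$. For $z\in A_i$ we have $|z|<2^{i+1}$, and
$$l(z):=\tau_j(y)-\tau_j(y+z)\in\big[\tfrac23L4^i,\tfrac43L4^i\big].$$
By the choice of $L$, inequality \eqref{eq:source} applies with $l=l(z)$ and $t=\tau_j(y+z)$. In every case $l+t+R+3=n$. Therefore
$$C\,\M f_j(p,y)\ge\kappa_nf_j(p,y)\ge ce^{-hR}\sum_{i<j,\ y_i=1}\ \sum_{z\in A_i}\frac1{\sqrt{l(z)}}\ge ce^{-hR}\sum_{i<j}y_i .$$
By the strong law of large numbers, $j^{-1}\sum_{i<j}y_i\to1/2$ for almost every $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For each $\eta>0$ there is $C_\eta$ such that $\Psi(t)\le\eta\Phi(t)+C_\eta t$ for $t\ge1$. Fix an integer $i\geq1$ and put $g_{i,j}=if_j/j$ for $j\ge i$. By Proposition \ref{prop:example}, $\Phi(g_{i,j})\le Cj\,g_{i,j}$ and $\|g_{i,j}\|_1\le Ci/j$. So
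$$\int_{\{g_{i,j}\ge1\}}\Psi(g_{i,j})\,d\mu\le Ci\,(\eta+C_\eta/j).$$
As $\eta$ is arbitrary, the left side tends to zero as $j\to\infty$. Choose $j(i)\ge i2^i$ for which it is at most $2^{-i}$, and put
$$g_i=g_{i,j(i)},\qquad f=\sup_ig_i .$$
Since $\sum_i\|g_i\|_1<\infty$, the function $f$ is integrable and the supremum is attained almost everywhere. Hence $\int\Psi(f)\,d\mu\le\Psi(1)+\sum_i2^{-i}<\infty$. By Proposition \ref{prop:example},
$$\M f\ge\sup_i\ i\,\frac{\M f_{j(i)}}{j(i)}=\infty\quad\text{almost everywhere.}$$

Each $\sigma_n$ is at most a constant multiple of $\beta_n$, and of a convex combination of the measures $\sigma_{i\epsilon,\epsilon}$, $i\geq0$, with constants independent of $n$. So the sequences $\beta_nf$ and $\sigma_{n\epsilon,\epsilon}f$ are unbounded almost everywhere, while each of their terms is finite almost everywhere. This proves the theorem for $\omega=1$.

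Finally, let $G$ have arbitrary finite center and let $\omega$ be arbitrary. The function $f$ is $K$-invariant, so for $x\in X$ and $k\in K$,
$$\int_K\beta_n^\omega f(k'x)\,dk'=\beta_nf(x),\qquad\beta_n^\omega f(kx)\le\|\omega\|_\infty\,\beta_nf(x).$$
When $\beta_nf(x)$ is finite, it follows that $\beta^\omega_nf(kx)\ge\frac12\beta_nf(x)$ on a set of $k$ of measure at least $1/(2\|\omega\|_\infty)$. For almost every $x$ there is a subsequence along which $\beta_nf(x)$ is finite and tends to infinity. The set of $k$ which belong to infinitely many of the corresponding sets again has measure at least $1/(2\|\omega\|_\infty)$. By Fubini's theorem,
$$\mu\Big\{\limsup_{n\to\infty}\beta_n^\omega f=\infty\Big\}\ge\frac1{2\|\omega\|_\infty}.$$
The same argument applies to $\sigma^\omega_{n\epsilon,\epsilon}$.
\end{proof}

\end{document}
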